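\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{define}{Definition}
\newtheorem*{remark}{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\Q{\mathbb Q}
\def\E{\mathbb E}\def\M{\mathbb M}\def\B{\mathbb B}\def\Sp{\mathbb S}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cZ{\mathcal Z}
\def\a{\alpha}\def\eps{\varepsilon}

\title[Ergodic sums for a fixed set]{Ergodic sums for toral translations: a limit theorem for a fixed set and a fixed starting point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
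We prove that the discrepancy of a translation of $\T^d$, $d\ge2$, relative to an arbitrary convex body has a limit distribution after division by $N^{(d-1)/2d}$. The body and the starting point are fixed, and only the translation vector is random. The same holds for every set of finite perimeter with $C^2$-rectifiable boundary, in particular for semialgebraic sets. The limit is non-degenerate exactly when the Gaussian curvature is nonzero on a set of positive area. For some Lipschitz domains there is no limit.
\end{abstract}
\maketitle

\section{Introduction}

Over a typical translation of the torus, a smooth function of mean zero has bounded ergodic sums. Indicator functions behave differently, and one can ask how their sums are distributed when the translation is chosen at random. For $\Omega\subset\T^d$ put
$$D_N(\Omega,\a,x)=\sum_{n=0}^{N-1}\chi_\Omega(x+n\a)-N\,{\rm Vol}(\Omega).$$
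If $d=1$, $\Omega$ is an interval and $(\a,x)$ is random, Kesten \cite{K} showed that $D_N/\ln N$ is asymptotically Cauchy, with a scale that depends on the arithmetic of the length of $\Omega$. From now on $d\ge2$. Our starting point is the following result.

\begin{theo}[Dolgopyat--Fayad \cite{DF1}]\label{ThDF}
Let $\cC$ be a convex body with analytic boundary of positive Gaussian curvature. Let $(r,\a,x)$ be uniform in $[a,b]\times\T^d\times\T^d$, where $0<a<b$ and $b\,\cC$ fits in the unit cube. Then $r^{-\frac{d-1}2}N^{-\frac{d-1}{2d}}D_N(r\cC,\a,x)$ converges in distribution to a law $\cD_\cC$.
\end{theo}

That paper also covers generic smooth bodies of positive curvature. Its authors expected that $r$ need not be random, and in \cite[Section 3.2]{DF3} they asked whether the torus and the point $x$ can be fixed. They proved a Cauchy law for random boxes in \cite{DF2}, and Wu \cite{Wu} treated a $\Z^2$-action, again with a random dilation. Work in progress that removes the extra randomness from higher-dimensional versions of Kesten's theorem, by equidistribution of affine lattices, is announced in \cite{Sem}; we have seen only its abstract.

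Here we keep only the randomness of $\a$, and we drop analyticity, smoothness, positivity of curvature and convexity.

\begin{define}
A Borel set $\Omega\subset\T^d$ is \emph{admissible} if it has finite perimeter and its reduced boundary is covered, up to a set of zero area, by countably many $C^2$ hypersurfaces.
\end{define}

The image in $\T^d$ of any convex body is admissible, because a convex function agrees with a $C^2$ function outside a set of arbitrarily small measure \cite{Al} (see also \cite{AH}). So are the images of bounded semialgebraic sets and of bounded $C^2$ domains. The boundary of an admissible set has a Gaussian curvature $\cK$ almost everywhere.

\begin{theo}\label{ThMain}
For every admissible $\Omega$ and every $x\in\T^d$ there is a law $\cD_{\Omega,x}$ with the following properties.

(a) If $\a$ has any absolutely continuous distribution on $\T^d$, then
$$\Delta_N:=\frac{D_N(\Omega,\a,x)}{N^{\frac{d-1}{2d}}}$$
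converges in distribution to $\cD_{\Omega,x}$. If $\a$ is uniform, the absolute moments of all orders $q<\frac{2d}{d+1}$ converge as well.

(b) The law $\cD_{\Omega,x}$ has mean zero. It is a point mass if and only if $\cK=0$ almost everywhere on the reduced boundary.
\end{theo}

A formula for $\cD_{\Omega,x}$ is given in Proposition \ref{PrLaw}. For the bodies of Theorem \ref{ThDF} the limit does not depend on the arithmetic of $r$, in contrast with dimension one.

\begin{theo}\label{ThFixed}
Let $\cC$ be as in Theorem \ref{ThDF} and fix $r\in(0,b)$. Let $x$ be arbitrary if $\cC$ has no center of symmetry, and let $x\notin rx_0+\Q^d$ if $\cC$ has center $x_0$. If $\a$ has an absolutely continuous distribution, then $r^{-\frac{d-1}2}N^{-\frac{d-1}{2d}}D_N(r\cC,\a,x)$ converges in distribution to $\cD_\cC$.
\end{theo}

The limit at the excluded points is described in Proposition \ref{PrConvex}.

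Conjecture 1 of \cite{DF1} asserts that for semialgebraic $\cC$ some normalization of $D_N$ has a limit law when the torus $\R^d/L$ and the pair $(\a,x)$ are random. A linear change of variables in Theorem \ref{ThMain} gives the following.

\begin{coro}
Let $\cC\subset\R^d$ be a compact semialgebraic set which is the closure of its interior, and whose boundary has a smooth point of nonzero Gaussian curvature. For every torus $\R^d/L$ in which $\cC$ embeds and every $x$, the variable $D_N/N^{\frac{d-1}{2d}}$ has a non-degenerate limit law when $\a$ has an absolutely continuous distribution. By conditioning, the same is true when $(L,\a,x)$ has a joint density supported on such tori.
\end{coro}

\begin{remark}
We do not settle the conjecture for the remaining semialgebraic sets, such as general polytopes, cylinders and cones. For them Theorem \ref{ThMain} says only that $\Delta_N\to0$ in probability.
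\end{remark}

We will see that $\Delta_N$ is tight for every set of finite perimeter. However, finite perimeter alone does not give convergence.

\begin{theo}\label{ThNo}
For every $x\in\T^2$ there is a Lipschitz domain $\Omega\subset\T^2$ such that $D_N(\Omega,\a,x)/N^{1/4}$, with $\a$ uniform, has no limit distribution.
\end{theo}

As in \cite{DF1}, which builds on \cite{Da,M1}, we isolate the resonant harmonics and view them as vectors of a random lattice. The main new point is that the frequencies of a basis of this lattice form an essentially uniform primitive integer matrix. The phases, which are randomized by $r$ and $x$ in \cite{DF1}, can then be studied through exponential sums over matrices. Related arithmetic descriptions of horospheres, and the use of Kloosterman sums on them, appear in \cite{M2,LM,EHL}.

\smallskip\noindent{\bf Plan of the paper.}
Section \ref{ScLaw} describes the limit. In Section \ref{ScNonRes} we discard the non-resonant terms, with $x$ fixed. Section \ref{ScFourier} gives a substitute for Herz's asymptotics \cite{He} of the Fourier coefficients. Section \ref{ScGeom} contains the equidistribution statement. Theorems \ref{ThMain}(a) and \ref{ThFixed} are proved in Section \ref{ScOsc}, and Theorems \ref{ThMain}(b) and \ref{ThNo} in Section \ref{ScNonDeg}.

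\section{The limit distributions}\label{ScLaw}

\subsection{Notation}\label{SSNot}
We write $e(t)=e^{2\pi it}$ and $T=N^{1/d}$. Constants $C,c>0$ may change from line to line. Unless stated otherwise, $\a$ is uniform.

Let $\sigma$ be the surface measure on the reduced boundary of $\Omega$ and $\nu$ the outer normal, so that $\nabla\chi_\Omega=-\nu\sigma$ (see \cite{AFP}). Two $C^2$ hypersurfaces have the same tangent plane and second fundamental form almost everywhere on their intersection, and $\nu$ is almost everywhere normal to the covering hypersurfaces. Hence $\cK$ is defined $\sigma$-almost everywhere, up to sign. Let $\Sigma=\{\cK\ne0\}$.

A \emph{patch} is, after a permutation of the coordinates, the graph of a $C^2$ function $h$ on an open ball in $\R^{d-1}$ of diameter less than $1$. It is \emph{curved} if $\nabla h$ is bi-Lipschitz. For a curved patch let $V$ be the open cone of nonzero vectors $\xi$ normal to it, let $y(\xi)$ be the point where $\xi$ is normal, and let $\phi(\xi)=\xi\cdot y(\xi)$. Then $\nabla\phi=y$. So $\phi$ is $C^2$, it is homogeneous of degree one, and its Hessian is nonzero.

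After removing a null set, we write $\Sigma$ as a disjoint union of Borel subsets of countably many curved patches. Let $\Sigma(\xi)$ be the set of $y\in\Sigma$ where $\xi$ is normal. For $y\in\Sigma(\xi)$ let $\cR(\xi,y)=\nabla^2\phi(\xi)$, computed on the corresponding patch. Let $s(\xi,y)$ be the signature of the Hessian at $y$ of the function $y'\mapsto-\xi\cdot y'$ on that patch, and put
\begin{equation}\label{Amp}
a(\xi,y)=\frac{i}{2\pi}\,\frac{\xi\cdot\nu(y)}{|\xi|}\,|\cK(y)|^{-1/2}\,e\big(s(\xi,y)/8\big).
\end{equation}
The area formula for the Gauss map gives
\begin{equation}\label{Area}
\int_{\Sp^{d-1}}\sum_{y\in\Sigma(\xi)}|a(\xi,y)|^2\,d\xi=\frac{\sigma(\Sigma)}{2\pi^2}<\infty .
\end{equation}

Let $G={\rm SL}(d+1,\R)$ and $\Gamma={\rm SL}(d+1,\Z)$. Fix an open set $\cF\subset G$ that projects injectively onto a subset of full measure of $G/\Gamma$, and normalize the Haar measure $\mu$ by $\mu(\cF)=1$. Let $\M_\R,\M_\Z,\M_\T$ be the groups of $d\times(d+1)$ matrices with entries in $\R,\Z,\T$. We write $g\in G$ as $\binom Xz$, with $X\in\M_\R$ and $z$ a row. For $m\in\Z^{d+1}$ we put $X_m=Xm$ and $Z_m=zm$. The matrix $y\otimes m$ has entries $y_im_j$. The set $\cZ$ consists of the primitive $m\in\Z^{d+1}$ whose first nonzero entry is positive.

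\subsection{The general case}
Let $\B$ be the compact group of all characters, continuous or not, of $\M_\T$. It is the Bohr compactification of $\M_\Z$, where $K\in\M_\Z$ is identified with $\Theta\mapsto e(\langle K,\Theta\rangle)$. Restricting a character to the $p$-torsion defines its reduction modulo a prime $p$. Let $\B^*$ be the set of characters whose reduction has rank $d$ for every $p$. It has Haar measure $v_d=\prod_{j=2}^{d+1}\zeta(j)^{-1}$. Let $\kappa$ be distributed according to Haar measure conditioned on $\B^*$. One should think of $\kappa$ as a random primitive integer matrix.

The indicator of $\B^*$ is a bounded limit of functions on finite quotients of $\B$. Hence
\begin{equation}\label{Tors}
\E\,\kappa(\Theta)=0\quad\text{unless $\Theta$ has finite order.}
\end{equation}
For $m\ne0$ the map $y\mapsto y\otimes m$ on $\T^d$ has finite kernel, so orthogonality of characters gives
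\begin{equation}\label{Bessel}
\E\Big|\sum_y w_y\,\kappa((x-y)\otimes m)\Big|^2\le C_m\sum_y|w_y|^2 .
\end{equation}
By \eqref{Area} and \eqref{Bessel}, for almost every $g$ the series
$$A_m=\sum_{y\in\Sigma(X_m)}a(X_m,y)\,\kappa((x-y)\otimes m),\qquad m\ne0,$$
converge in mean square. For a given $g$ only countably many values of $\kappa$ occur, labelled by $m$ and by a patch. By \eqref{Tors} their joint moments are Borel functions of $g$. They therefore define a conditional law given $g$, and we take $g$ distributed according to $\mu$ on $\cF$.

Fix a smooth even function $0\le\eta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\eps<1/2$, $\xi\in\R^d$ and $Z\in\R$ put
$$\varphi_\eps(\xi)=\eta(\eps|\xi|)-\eta(2|\xi|/\eps),\qquad \Phi_\eps(\xi,Z)=\varphi_\eps(\xi)\eta(\eps Z).$$
Thus $\varphi_\eps=1$ for $\eps\le|\xi|\le1/\eps$, and $\varphi_\eps$ is supported in $\eps/2\le|\xi|\le2/\eps$. Define the finite sum
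\begin{equation}\label{Leps}
\cL_\eps=\sum_{m\ne0}\Phi_\eps(X_m,Z_m)\,\frac{A_m}{|X_m|^{\frac{d+1}2}}\,\frac{e(Z_m)-1}{2\pi iZ_m}.
\end{equation}

\begin{prop}\label{PrLaw}
As $\eps\to0$, $\cL_\eps$ converges to a limit $\cL$ in $L^q$ for every $q<\frac{2d}{d+1}$, and $\cD_{\Omega,x}$ is the law of $\cL$.
\end{prop}

\subsection{Convex bodies}
Let $\Omega$ be a convex body embedded in $\T^d$. For almost every $\xi$, the form $y\mapsto\xi\cdot y$ attains its maximum over the body at a single point $y_+(\xi)$. Put $\cK^{-1/2}(\xi)=|\cK(y_+(\xi))|^{-1/2}$ if this point lies in $\Sigma$, and $\cK^{-1/2}(\xi)=0$ otherwise.

\begin{prop}\label{PrConvex}
With the summation method \eqref{Leps},
\begin{equation}\label{LConv}
\cL=\frac1{\pi^2}\sum_{m\in\cZ}\sum_{p\ge1}\frac{k(p,m)\sin(\pi pZ_m)}{|X_m|^{\frac{d+1}2}\,Z_m\,p^{\frac{d+3}2}},
\end{equation}
where, for certain random phases $b_m,b_m'\in\T$,
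$$k(p,m)=\cK^{-\frac12}(X_m)\sin2\pi\big(pb_m-\tfrac{d-1}8\big)+\cK^{-\frac12}(-X_m)\sin2\pi\big(pb'_m-\tfrac{d-1}8\big).$$

(a) Suppose that for almost every $\xi$ the matrices $\cR(\xi,y)$, $y\in\Sigma(\xi)$, are linearly independent over $\Q$. Then the $b_m,b'_m$ are uniform, independent, and independent of $g$.

(b) Suppose that $\Omega$ is symmetric about $x_0$. Then
$$b_m=\beta_m-m\cdot\theta-Z_m/2,\qquad b'_m=\beta_m+m\cdot\theta+Z_m/2,$$
where $g,\theta$ and the $\beta_m$ are independent and the $\beta_m$ are uniform. If $x-x_0\notin\Q^d$, then $\theta$ is uniform on $\T^{d+1}$. If $x-x_0$ has order $Q$ in $\T^d$, then $\theta$ is uniform on the points of order $Q$ in $\T^{d+1}$.
\end{prop}

Case (a), and case (b) with $x-x_0\notin\Q^d$, give the two series found in \cite{DF1}.

\section{Non-resonant terms}\label{ScNonRes}

In this section $\Omega$ is any set of finite perimeter. Let $c_k$ be the Fourier coefficients of $\chi_\Omega$. We have $\|\chi_\Omega(\cdot+h)-\chi_\Omega\|_2^2\le C|h|$. Parseval's identity, averaged over $|h|\le1/R$, gives the standard bound
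\begin{equation}\label{Besov}
\sum_{|k|\ge R}|c_k|^2\le C/R .
\end{equation}
From now on the sum defining $D_N$ runs over $1\le n\le N$, which changes $D_N$ by at most $1$. With $H_N(t)=\sum_{n=1}^Ne(nt)$ we have
$$D_N=\sum_{k\ne0}c_k\,e(k\cdot x)\,H_N(k\cdot\a),$$
and the series converges unconditionally in $L^2(d\a)$. Let $\{t\}\in(-\frac12,\frac12]$ be congruent to $t$ modulo $1$, and put
$$\Delta_{N,\eps}=T^{-\frac{d-1}2}\sum_{k\ne0}\Phi_\eps\big(k/T,N\{k\cdot\a\}\big)\,c_k\,e(k\cdot x)\,H_N(k\cdot\a).$$

\begin{prop}\label{PrTail}
For every $x$ and $1\le q<\frac{2d}{d+1}$ we have $\sup_N\|\Delta_N\|_q<\infty$ and
$$\limsup_{N\to\infty}\|\Delta_N-\Delta_{N,\eps}\|_q\le C\eps^c .$$
\end{prop}

We may take $q$ so close to $\frac{2d}{d+1}$ that $\rho=\frac dq-\frac{d+1}2$ satisfies $0<\rho<1-\frac1q$. Each $k\ne0$ is uniquely $pk_0$, where $p\in\Z$ and $k_0$ is primitive with positive first nonzero entry. For $R,P\in\{1,2,4,\dots\}$ let $B(R,P)$ be the set of $k$ with $R\le|k_0|<2R$ and $P\le|p|<2P$. By \eqref{Besov},
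\begin{equation}\label{Block}
\sum_{k\in B(R,P)}|c_k|^2\le\frac C{RP}.
\end{equation}

\begin{lemma}\label{LmBlock}
Let $|w_k|\le|c_k|$, and let $H\in L^q(\T)$ have mean zero. Then
\begin{align}
\Big\|\sum_{k\in B(R,P)}w_kH(k\cdot\a)\Big\|_q&\le CR^\rho\|H\|_q,\label{Bq}\\
\Big\|\sum_{k\in B(R,P)}w_kH_N(k\cdot\a)\Big\|_2&\le CN^{1/2}R^{-1/2}P^{-1/4}.\label{B2}
\end{align}
\end{lemma}

\begin{proof}
Consider the map $(U_{k_0})\mapsto\sum_{k_0}\big(U_{k_0}(k_0\cdot\a)-\int U_{k_0}\big)$, defined on families of functions on $\T$. It is bounded from $\ell^1(L^1)$ to $L^1$. It is also bounded from $\ell^2(L^2)$ to $L^2$, since the summands have disjoint spectra. By interpolation it is bounded from $\ell^q(L^q)$ to $L^q$. (This is a form of the von Bahr--Esseen inequality for pairwise independent variables.)

Take $U_{k_0}(t)=\sum_{P\le|p|<2P}w_{pk_0}H(pt)$. Then
$$\|U_{k_0}\|_q^2\le2P\,\|H\|_q^2\sum_p|c_{pk_0}|^2 .$$
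There are $O(R^d)$ vectors $k_0$. By H\"older's inequality and \eqref{Block}, the $\ell^q(L^q)$ norm of the family is at most $CR^{\frac dq-\frac d2}R^{-\frac12}\|H\|_q$. This is \eqref{Bq}.

Now let $H=H_N$. The equation $np=n'p'$ has at most $N\gcd(p,p')/P$ solutions with $1\le n,n'\le N$. Moreover $\sum_{P\le|p'|<2P}\gcd(p,p')\le CP\tau(|p|)\le CP^{3/2}$, where $\tau$ is the divisor function. Therefore
$$\|U_{k_0}\|_2^2\le\frac NP\sum_{p,p'}\gcd(p,p')\,|c_{pk_0}c_{p'k_0}|\le CNP^{1/2}\sum_p|c_{pk_0}|^2 .$$
Summing over $k_0$ gives \eqref{B2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrTail}]
We have $\|H_N\|_q\le CN^{1-1/q}=CT^{\frac{d-1}2-\rho}$. By Lemma \ref{LmBlock} with $H=H_N$, the $L^q$ norm of a block, divided by $T^{\frac{d-1}2}$, is at most
\begin{equation}\label{Sum}
C\min\big((R/T)^\rho,\,(T/R)^{1/2}P^{-1/4}\big)\le C\min(R/T,T/R)^cP^{-c}.
\end{equation}
The sum over $R$ and $P$ is bounded, which proves the first claim.

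Next take $w_k=c_ke(k\cdot x)(1-\varphi_\eps(k/T))$. Only blocks with $R\le\eps T$ or $4RP\ge T/\eps$ occur, and the sum of \eqref{Sum} over these blocks is $O(\eps^c)$.

It remains to bound $T^{-\frac{d-1}2}\sum w_kH'(k\cdot\a)$, where now
$$w_k=c_ke(k\cdot x)\varphi_\eps(k/T),\qquad H'(t)=H_N(t)\big(1-\eta(\eps N\{t\})\big).$$
The mean of $H'$ is $O(1/\eps)$. The sum $\sum w_k$ is the value at $x$ of the convolution of $\chi_\Omega$ with a kernel of $L^1$ norm $O_\eps(1)$. So the mean of $H'$ contributes $O_\eps(T^{-\frac{d-1}2})$. Since $|H_N(t)|\le1/|\{t\}|$, we have $\|H'-\int H'\|_q\le C(\eps N)^{1-1/q}$. The blocks that occur have $R\le2T/\eps$, and for each $R$ there are $O(\ln(1/\eps))$ values of $P$. By \eqref{Bq} their total contribution is $O(\eps^{1-1/q-\rho}\ln(1/\eps))$.
\end{proof}

\section{Asymptotics of the Fourier coefficients}\label{ScFourier}

For an admissible set the stationary phase formula may fail pointwise. We show that it holds on average. Let $\delta_y$ denote the standard basis of $\ell^2(\T^d)$.

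\begin{prop}\label{PrFourier}
For every $\delta>0$ there are finitely many curved patches, with data $V_j,y_j,\phi_j$, and continuous functions $a_j$ on $\R^d\setminus\{0\}$, homogeneous of degree zero and supported in $V_j$, such that
\begin{gather}
\limsup_{R\to\infty}R^{-d}\sum_{0<|k|\le R}\Big||k|^{\frac{d+1}2}c_k-\sum_ja_j(k)e(-\phi_j(k))\Big|\le C\delta,\label{F1}\\
\int_{\Sp^{d-1}}\Big\|\sum_ja_j(\xi)\delta_{y_j(\xi)}-\sum_{y\in\Sigma(\xi)}a(\xi,y)\delta_y\Big\|_{\ell^2}^2d\xi\le C\delta^2.\label{F2}
\end{gather}
\end{prop}

\subsection{One patch}
Consider a patch given by $h$ on a ball $B$, and let $u\in L^2(B)$ have compact support. For $l\in\Z^{d-1}$ and $\lambda\in\Z$ put
$$I_\lambda(l)=\int u(t)\,e(-l\cdot t-\lambda h(t))\,dt .$$
By Parseval's identity,
\begin{equation}\label{Pars}
\sum_l|I_\lambda(l)|^2=\|u\|_2^2 .
\end{equation}

\begin{lemma}\label{LmPatch}
(a) If $U$ is a neighborhood of $\nabla h({\rm supp}\,u)$, then $\sum_{-l/\lambda\notin U}|I_\lambda(l)|^2\to0$ as $|\lambda|\to\infty$.

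(b) Suppose that the patch is curved and $u$ is smooth. If $-l/\lambda=\nabla h(t_0)$ with $t_0\in B$, put
$$J_\lambda(l)=\frac{u(t_0)}{|\det\lambda h''(t_0)|^{1/2}}\;e\Big(-l\cdot t_0-\lambda h(t_0)-\tfrac18\,{\rm sgn}\,(\lambda h''(t_0))\Big),$$
where ${\rm sgn}$ is the signature. Otherwise put $J_\lambda(l)=0$. Then $\sum_l|I_\lambda(l)-J_\lambda(l)|^2\to0$ as $|\lambda|\to\infty$.
\end{lemma}

\begin{proof}
(a) Let $f_\lambda=u\,e(-\lambda h)$. For fixed $\tau\in\R^{d-1}$ and large $|\lambda|$,
$$\sum_l|I_\lambda(l)|^2e(\tau\cdot l/\lambda)=\int f_\lambda(t+\tau/\lambda)\overline{f_\lambda(t)}\,dt\longrightarrow\int|u|^2e(-\tau\cdot\nabla h)\,dt .$$
By L\'evy's continuity theorem, the measures with mass $|I_\lambda(l)|^2$ at $-l/\lambda$ converge weakly to the image of $|u|^2dt$ under $\nabla h$.

(b) By conjugation we may assume $\lambda>0$. Choose a ball $B'\Subset B$ whose interior contains ${\rm supp}\,u$. By (a) we need only consider the $O(\lambda^{d-1})$ vectors $l$ with $t_0\in B'$.

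Let $h_\lambda$ be the mollification of $h$ at scale $\lambda^{-1/2}$ by a smooth compactly supported kernel whose moments of orders one and two vanish. Since $h\in C^2$, uniformly on $B'$ we have
$$h_\lambda-h=o(\lambda^{-1}),\qquad\nabla h_\lambda-\nabla h=o(\lambda^{-1/2}),\qquad\partial^\beta h_\lambda=O(\lambda^{|\beta|/2-1})\quad(|\beta|\ge2).$$
By \eqref{Pars}, replacing $h$ by $h_\lambda$ changes $I_\lambda$ by $o(1)$ in $\ell^2$. With $t=t_0+\tau/\sqrt\lambda$ the modified integral is
$$\lambda^{-\frac{d-1}2}e(-l\cdot t_0-\lambda h(t_0))\int u(t_0+\tau/\sqrt\lambda)\,e(-\psi(\tau))\,d\tau,$$
where $\psi(\tau)=\lambda\big(h_\lambda(t_0+\tau/\sqrt\lambda)-h(t_0)\big)-\sqrt\lambda\,\nabla h(t_0)\cdot\tau$.

On the support of the integrand, each derivative of $\psi$ of order at least two is bounded. Also $|\nabla\psi|\ge c|\tau|-o(1)$, because $\nabla h$ is bi-Lipschitz. After a smooth cutoff, $d$ integrations by parts show that the region $|\tau|\ge M$ contributes $O(1/M)$ for large $M$. The same holds for the quadratic phase $\frac12\tau\cdot h''(t_0)\tau$, and $\psi$ differs from this phase by $o(1)$ on bounded sets. All these estimates are uniform in $t_0\in B'$. Fresnel's formula now shows that the modified integral equals $J_\lambda(l)+o(\lambda^{-\frac{d-1}2})$ uniformly. This proves (b).
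\end{proof}

\subsection{Proof of Proposition \ref{PrFourier}}
For a sequence $f$ on $\Z^d$ put
$$[f]=\limsup_{R\to\infty}R^{-\frac{d+1}2}\sum_{|k|\le R}|f(k)| .$$
This is a seminorm, and $[f]^2\le C\limsup R^{-1}\sum_{|k|\le R}|f(k)|^2$. Since
$$|k|^{\frac{d+1}2}c_k=\frac i{2\pi}|k|^{\frac{d-1}2}\,\frac k{|k|}\cdot\widehat{\nu\sigma}(k),$$
it is enough to approximate $\widehat{\nu\sigma}$ in this seminorm.

Choose finitely many disjoint compact subsets $E_j$ of the reduced boundary, whose complement $E'$ satisfies $\sigma(E')\le\delta^2$. We can arrange that each $E_j$ lies either in one of the chosen Borel pieces of $\Sigma$, or outside $\Sigma$ in a patch whose curvature vanishes on $E_j$.

\emph{The remainder.} Let $\omega_R$ be a nonnegative smooth mollifier at scale $1/R$ with $|\widehat\omega_R(k)|\ge\frac12$ for $|k|\le R$. We have $|(\nu\sigma)*\omega_R|=|\chi_\Omega*\nabla\omega_R|\le CR$. For large $R$, a ball of radius $C/R$ meets at most one $E_j$, in a set of area at most $CR^{1-d}$, where $C$ depends only on $d$. Hence $|(\nu\sigma|_{E'})*\omega_R|\le CR$, with $C$ independent of the $E_j$. The $L^1$ norm of this function is at most $\delta^2$, so its squared $L^2$ norm is at most $CR\delta^2$. Thus $E'$ contributes $O(\delta)$ to the seminorm.

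\emph{Flat pieces.} Write $k=(l,\lambda)$ in the coordinates of the patch. The components of the Fourier transform of $\nu\sigma|_{E_j}$ have the form $I_\lambda(l)$. If the curvature vanishes on $E_j$, then $\nabla h({\rm supp}\,u)$ is a compact null set, by the area formula. Enclose it in a finite union $U$ of open cubes. By Lemma \ref{LmPatch}(a), \eqref{Pars} and the Cauchy--Schwarz inequality,
$$\sum_{|l|\le R}|I_\lambda(l)|\le\big(C\|u\|_2\,{\rm Vol}(U)^{1/2}+o(1)\big)R^{\frac{d-1}2}\qquad(|\lambda|\le R,\ |\lambda|\to\infty).$$
Since ${\rm Vol}(U)$ can be arbitrarily small, $[I]=0$.

\emph{Curved pieces.} Let $W=\sqrt{1+|\nabla h|^2}$. Approximate $\nu\chi_{E_j}$ in $L^2$ of the patch by a vector field $\nu_j$ such that $u=W\nu_j$ is a smooth compactly supported function of $t$. By \eqref{Pars} the error in the seminorm is as small as we wish. By Lemma \ref{LmPatch}(b), $[I-J]=0$. Since $|k|=|\lambda|W$ and $|\cK|=|\det h''|W^{-d-1}$ at the stationary point,
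$$J_\lambda(l)=|k|^{-\frac{d-1}2}\,\nu_j(y)\,|\cK(y)|^{-1/2}\,e\big(-\phi_j(k)+s(k,y)/8\big),\qquad y=y_j(k).$$
Define $a_j(\xi)$ by \eqref{Amp}, with $\nu_j$ in place of $\nu$ and $y=y_j(\xi)$. This gives \eqref{F1}. By the area formula, the square root of the left side of \eqref{F2} is at most $C\sigma(E')^{1/2}+C\sum_j\|\nu_j-\nu\chi_{E_j}\|_{L^2}$, and \eqref{F2} follows. \qed

\section{Geometry of the space of lattices}\label{ScGeom}

\subsection{Integer matrices}
Regard $\a$ as a row and put
$$\Lambda(N,\a)=\begin{pmatrix}T^{-1}I_d&0\\N\a&N\end{pmatrix}.$$
For $\gamma=\binom Ku\in\Gamma$ with $K=K_\gamma\in\M_\Z$,
\begin{equation}\label{Dani}
\Lambda(N,\a)\gamma=\binom{K/T}{N(\a K+u)}.
\end{equation}
We use the equidistribution of expanding horospheres \cite[Theorem 5.8]{MS}: as $N\to\infty$, the law of $\Lambda(N,\a)\Gamma$ converges weakly to the Haar probability measure on $G/\Gamma$. We refine it as follows. Let $G_0\subset G$ be the set where the upper left $d\times d$ block is invertible.

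\begin{prop}\label{PrEq}
Let $F$ be a real $C^1$ function on an open cone $O\subset\M_\R$, positively homogeneous of degree one. Let $W\in C_c(G_0)$ be supported where $X\in O$, and let $\ell\in\Z^d$. Then, as $N\to\infty$,
$$\int_{\T^d}e(\ell\cdot\a)\sum_{\gamma\in\Gamma}W(\Lambda(N,\a)\gamma)\,e(F(K_\gamma))\,d\a$$
tends to $\int_GW(g)\,\E\,\kappa(\nabla F(X))\,d\mu(g)$ if $\ell=0$, and to $0$ otherwise.
\end{prop}

We first unfold the integral. The matrices $K_\gamma$ are exactly the \emph{primitive} ones, those of rank $d$ modulo every prime. Given $K$, the row $u$ is determined up to adding $jK$ with $j\in\Z^d$. Summing over $j$ extends the integration to $\a\in\R^d$.

For $X$ of rank $d$, let $z(X)$ be the row orthogonal to the rows of $X$ that completes $X$ to determinant one. Then $g=\binom X{z(X)+sX}$ defines coordinates $(X,s)$ on $G$, with $s\in\R^d$. Put $\Psi(X)=\int W(X,s)\,ds$. In \eqref{Dani}, $s$ equals $NT\a$ plus a constant, and $(NT)^d=N^{d+1}$. Hence for any function $f$,
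\begin{equation}\label{Unfold}
\int_{\T^d}\sum_\gamma W(\Lambda(N,\a)\gamma)f(K_\gamma)\,d\a=N^{-d-1}\sum_{K\text{ primitive}}\Psi(K/T)f(K).
\end{equation}
Note that $N^{d+1}=T^{\dim\M_\R}$, so the right side has the normalization of a Riemann sum.

\subsection{The case $\ell=0$}

\begin{lemma}\label{LmWeyl}
Let $F$ be as above, $\Psi\in C_c(O)$, and $E=\{X\in O:\nabla F(X)\in\M_\Z\}$. Then
$$N^{-d-1}\sum_{K\in\M_\Z}\Psi(K/T)\,e(F(K))\longrightarrow\int_E\Psi\,dX .$$
\end{lemma}

\begin{proof}
Suppose first that some partial derivative $\partial F$, in the direction of an elementary matrix $K_1$, takes no integer value on ${\rm supp}\,\Psi$. Write $\Psi=\Psi_1\cdot(e(\partial F)-1)$ with $\Psi_1\in C_c(O)$. By homogeneity, $F(K+K_1)-F(K)=\partial F(K/T)+o(1)$ uniformly. So the expression equals
$$N^{-d-1}\sum_K\Psi_1(K/T)\big(e(F(K+K_1))-e(F(K))\big)+o(1),$$
which tends to zero by summation by parts. By a partition of unity, the lemma holds whenever ${\rm supp}\,\Psi$ is disjoint from $E$.

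We may therefore multiply $\Psi$ by a cutoff equal to $1$ near the compact set $E_0=E\cap{\rm supp}\,\Psi$ and supported in a small compact neighborhood $E_1$ of $E_0$. Suppose that the grid cube of side $1/T$ with corner $K/T$ contains a point $X\in E_0$. By Taylor's formula and Euler's identity,
$$F(K)=TF(X)+\langle\nabla F(X),K-TX\rangle+o(1)=\langle\nabla F(X),K\rangle+o(1).$$
Thus $e(F(K))=1+o(1)$. These cubes cover $E_0$, and the other cubes meeting $E_1$ have total volume at most ${\rm Vol}(E_1\setminus E_0)+o(1)$. Letting $E_1$ shrink to $E_0$ proves the lemma.
\end{proof}

Let $\chi_M$ be the indicator of having rank $d$ modulo all primes $p\le M$. It is a finite combination of functions $e(\langle K,\Theta\rangle)$ with $\Theta$ rational. Applying the lemma to each $F+\langle\cdot,\Theta\rangle$ gives
$$N^{-d-1}\sum_K\chi_M(K)\Psi(K/T)e(F(K))\longrightarrow\int\Psi(X)\int_\B\chi_M(\kappa)\,\kappa(\nabla F(X))\,d\kappa\,dX,$$
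where $d\kappa$ is Haar measure.

We now use Ekedahl's sieve \cite[Lemma 21]{PS}: for two coprime integer polynomials, the set of integer points at which both are divisible by a common prime $p>M$ has upper density tending to zero as $M\to\infty$. Apply it to two maximal minors of $K$ and let $M\to\infty$. We find that \eqref{Unfold}, with $f=e(F)$, tends to
$$v_d\int\Psi(X)\,\E\,\kappa(\nabla F(X))\,dX .$$
Comparing the case $F=0$ with the equidistribution of horospheres gives
\begin{equation}\label{Haar}
d\mu=v_d\,dX\,ds .
\end{equation}
This proves Proposition \ref{PrEq} for $\ell=0$.

\subsection{The case $\ell\ne0$}
Write $\gamma=\left(\begin{smallmatrix}B&k\\u'&u''\end{smallmatrix}\right)$ and $K=(B\,|\,k)$, with $B$ of size $d\times d$. On the support of $W$, the matrix $B/T$ stays in a compact subset of ${\rm GL}(d,\R)$ and $N(\a B+u')=O(1)$. Hence $\a=\a_K+o(1)$, where $\a_K=-u'B^{-1}$. We have $\a_KB\in\Z^d$ and $\a_Kk+u''=1/\det B$.

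Let $Q=|\det B|\asymp T^d$. The matrix $K$ is primitive exactly when $k$ generates $\Z^d/B\Z^d$. So we need only consider $B$ for which there is a surjection $\iota:\Z^d\to\Z/Q\Z$ with kernel $B\Z^d$. Define
$$b(k)=e\big(\iota(\ell)\,\iota(k)^{-1}/\det B\big)$$
if $\iota(k)$ is invertible, and $b(k)=0$ otherwise. Then $e(\ell\cdot\a_K)=b(k)$ for primitive $K$. By \eqref{Unfold} it suffices to show that the average over $B$ of $|S_B|$ tends to zero, where
$$S_B=T^{-d}\sum_k\Psi(K/T)\,e(F(K))\,b(k)=O(1).$$

Fix an integer $J\ge2$. Call $B$ \emph{good} if there is a prime $p>J^2$ which divides $\det B$ exactly once and for which $\ell\notin B\Z^d+p\Z^d$. For a given large $p$ this condition depends on $B$ modulo $p^2$ and has density at least $c/p$. Indeed, choose the first $d-1$ columns so that, together with $\ell$, they are independent modulo $p$. Then $\det B$ is a linear form in the last column which is nonzero modulo $p$. Since $\sum1/p=\infty$, the Chinese remainder theorem shows that good matrices have density one.

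Let $B$ be good, and average $S_B$ over the shifts $k\mapsto k+j\ell$, $0\le j<J$. Under such a shift $F$ changes by $j$ times a directional derivative at $K/T$, plus $o(1)$. The ball $|k|\le CT$ contains boundedly many points of each class modulo $B\Z^d$. Therefore
$$|S_B|\le\frac CQ\sum_{k\bmod B\Z^d}M(k)+o(1),\qquad M(k)=\sup_t\Big|\frac1J\sum_{j=0}^{J-1}b(k+j\ell)e(jt)\Big|.$$
A trigonometric polynomial $f$ with $J$ consecutive frequencies satisfies $\|f\|_\infty^4\le2J\|f\|_4^4$, by the Cauchy--Schwarz inequality for the coefficients of $f^2$. Thus
$$M(k)^4\le\frac2{J^3}\sum_{j_1+j_2=j_3+j_4}b(k+j_1\ell)\,b(k+j_2\ell)\,\overline{b(k+j_3\ell)\,b(k+j_4\ell)} .$$
The terms with $\{j_1,j_2\}=\{j_3,j_4\}$ contribute at most $4/J$. In every other term these two sets are disjoint, and its average over $k$ factors into an average modulo $p$ and an average modulo $Q/p$. We bound the second by $1$. The first is
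$$\frac1p\sum_te\Big(\frac wp\big((t+j_1\lambda)^{-1}+(t+j_2\lambda)^{-1}-(t+j_3\lambda)^{-1}-(t+j_4\lambda)^{-1}\big)\Big),$$
where inverses are taken modulo $p$, the poles are omitted, and $\lambda=\iota(\ell)$ and $w$ are nonzero modulo $p$. Since $p>J^2$, the rational function in the phase is nonconstant. Its poles are simple and there are at most four of them. Weil's bound for such a function (see \cite{CP}) says that the sum is $O(\sqrt p)$, with an absolute constant.

The average of $M(k)^4$ is therefore $O(1/J+p^{-1/2})=O(1/J)$. Hence $|S_B|\le CJ^{-1/4}+o(1)$ uniformly over good $B$. Letting $N\to\infty$ and then $J\to\infty$ completes the proof of Proposition \ref{PrEq}. \qed

\section{Oscillating terms}\label{ScOsc}

\subsection{Joint convergence}
With probability tending to one, there is a unique $\gamma$ such that $g_N=\Lambda(N,\a)\gamma\in\cF$. Let $K_N=K_\gamma$ and put
$$A(k)=|k|^{\frac{d+1}2}c_k\,e(k\cdot x).$$

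\begin{prop}\label{PrJoint}
For every finite set of nonzero vectors $m$, the variables $\big(\a,g_N,(A(K_Nm))_m\big)$ converge in distribution to $\big(\a,g,(A_m)_m\big)$, where $\a$ is independent of $(g,(A_m)_m)$.
\end{prop}

\begin{proof}
Let $f$ be a bounded Lipschitz function and $\ell\in\Z^d$. Let $W$ be continuous, with compact support in the open set of full measure where $g\in\cF\cap G_0$ and $X_m\ne0$ for all the given $m$. It suffices to show that
\begin{equation}\label{Test}
\int e(\ell\cdot\a)\,W(g_N)\,f\big((A(K_Nm))_m\big)\,d\a\longrightarrow\chi_{\{\ell=0\}}\;\E\big[W(g)f((A_m)_m)\big].
\end{equation}
Take the data of Proposition \ref{PrFourier}, and replace $A(k)$ and $A_m$ by
$$\sum_ja_j(k)\,e(k\cdot x-\phi_j(k))\qquad\text{and}\qquad\sum_ja_j(X_m)\,\kappa\big((x-y_j(X_m))\otimes m\big).$$
Each $k$ equals $Km$ for $O(T^{d^2})$ matrices $K$ of norm $O(T)$. So by \eqref{Unfold} and \eqref{F1} the left side of \eqref{Test} changes by $O(\delta)+o(1)$. By \eqref{Haar}, the direction of $X_m$ has a bounded density under $|W|\,d\mu$. So by \eqref{Bessel} and \eqref{F2} the right side changes by $O(\delta)$. The constants do not depend on $\delta$.

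The new variables are bounded, so we may replace $f$ by a polynomial in them and their conjugates. Expand it, and absorb the factors $a_j(X_m)$ and $\overline{a_j(X_m)}$ into $W$. Each resulting term has the form treated in Proposition \ref{PrEq}, with
$$F(X)=\sum l_{m,j}\big(x\cdot Xm-\phi_j(Xm)\big),\qquad l_{m,j}\in\Z .$$
Since $\nabla F(X)=\sum l_{m,j}(x-y_j(Xm))\otimes m$, its limit is the corresponding term on the right side. Letting $\delta\to0$ proves \eqref{Test}.
\end{proof}

\subsection{Proof of Theorem \ref{ThMain}(a) and Proposition \ref{PrLaw}}
The lattice $g_N\Z^{d+1}$ consists of the vectors $(k/T,N(k\cdot\a+j))$ with $(k,j)\in\Z^{d+1}$. If $N>4/\eps$, those in the support of $\Phi_\eps$ satisfy $k\cdot\a+j=\{k\cdot\a\}$. With $X_m,Z_m$ computed from $g_N$, this gives
$$\Delta_{N,\eps}=\sum_{m\ne0}\Phi_\eps(X_m,Z_m)\,\frac{A(K_Nm)}{|X_m|^{\frac{d+1}2}}\,\frac{H_N(Z_m/N)}N .$$
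The function $H_N(Z/N)/N$ tends to $(e(Z)-1)/2\pi iZ$ locally uniformly. When $g_N$ lies in a given compact set, only a fixed finite set of $m$ contributes. Proposition \ref{PrJoint} therefore shows that $(\a,\Delta_{N,\eps},\Delta_{N,\eps'})$ converges in distribution to $(\a,\cL_\eps,\cL_{\eps'})$.

By Fatou's lemma and Proposition \ref{PrTail}, $\cL_\eps\in L^q$ and $\|\cL_\eps-\cL_{\eps'}\|_q\le C(\eps^c+\eps'^c)$. So $\cL_\eps$ has a limit $\cL$ in $L^q$. Using Proposition \ref{PrTail} again, $(\a,\Delta_N)$ converges in distribution to $(\a,\cL)$, whose components are independent.

This proves convergence when $\a$ has a continuous density. The general case follows by approximating the density in $L^1$. The bounds on $\|\Delta_N\|_q$ give convergence of the moments. They also give $\E\cL=0$, since $\Delta_N$ has mean zero. \qed

\subsection{Relations between the phases}
The next lemma replaces the use of analyticity in \cite{DF1}. Eliminating ridge functions by finite differences is a classical device, familiar from the Darmois--Skitovich theorem. We combine it with homogeneity.

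\begin{lemma}\label{LmRel}
Let $\mathcal Q\subset\M_\T$ be countable. For almost every $X$ the following holds. Let $l_{m,y}$, for $m\in\cZ$ and $y\in\Sigma(X_m)$, be integers of which finitely many are nonzero. If $\sum l_{m,y}\,y\otimes m\in\mathcal Q$, then
\begin{equation}\label{Rel}
\sum_yl_{m,y}\,\cR(X_m,y)=0\qquad\text{for every }m\in\cZ.
\end{equation}
\end{lemma}

\begin{proof}
There are countably many choices of the vectors $m$, the patches, the integers, and a lift to $\M_\R$ of an element of $\mathcal Q$. Fix one choice. The relation then says that $X$ lies in a given level set $E$ of $\nabla F$, where $F(X)=\sum_{i=1}^nF_i(Xm_i)$. Here the $m_i$ are pairwise non-proportional, and each $F_i$ is an integer combination of functions $\phi$. We must show that $\nabla^2F_1(Xm_1)=0$ almost everywhere on $E$.

The derivative of a $C^1$ map vanishes almost everywhere on a level set. Fix $v\in\R^d$, and fix $w\in\R^{d+1}$ with $w\cdot m_1=1$. Differentiating $F$ twice in the direction $v\otimes w$, we get almost everywhere on $E$
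$$\sum_if_i(Xm_i)=0,\qquad f_i(\xi)=(w\cdot m_i)^2\;v\cdot\nabla^2F_i(\xi)v .$$
Each $f_i$ is homogeneous of degree $-1$. Suppose that this identity holds, with $f_1(Xm_1)\ne0$, on a set $E'$ of finite positive measure.

For $i\ge2$ choose $w_i$ with $w_i\cdot m_i=0$ and $w_i\cdot m_1=1$. For $I\subset\{2,\dots,n\}$ and $\tau>0$ put
$$X_I=X+\tau\sum_{i\in I}(Xm_1)\otimes w_i .$$
The maps $X\mapsto X_I$ are linear and tend to the identity as $\tau\to0$. So for small $\tau$ there is an $X$ such that all the $X_I$ lie in $E'$. For $i\ge2$, the vector $X_Im_i$ does not depend on whether $i\in I$. On the other hand $X_Im_1=(1+\tau|I|)Xm_1$. Summing the identity over $I$ with signs $(-1)^{|I|}$ gives
$$0=f_1(Xm_1)\sum_I\frac{(-1)^{|I|}}{1+\tau|I|}=f_1(Xm_1)\int_0^1(1-t^\tau)^{n-1}dt,$$
a contradiction. Letting $v$ run over a countable dense set completes the proof.
\end{proof}

Put $\zeta_{m,y}=\kappa((x-y)\otimes m)$ for $m\in\cZ$ and $y\in\Sigma(X_m)$. Take for $\mathcal Q$ the group generated by the elements of finite order and the matrices $x\otimes m$. By \eqref{Tors} and the lemma, for almost every $X$,
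\begin{equation}\label{Mom}
\E\prod\zeta_{m,y}^{\,l_{m,y}}\ne0\quad\Longrightarrow\quad\text{\eqref{Rel} holds.}
\end{equation}

\subsection{Proof of Proposition \ref{PrConvex} and Theorem \ref{ThFixed}}
For almost every $\xi$, the set $\Sigma(\xi)$ is contained in $\{y_+,y_-\}$, where $y_+=y_+(\xi)$ and $y_-=y_+(-\xi)$. At a density point of a piece of $\Sigma$, convexity makes the second fundamental form of the patch semidefinite, hence definite. Thus $s(\xi,y_\pm)=\pm(d-1)$.

Take $\xi=X_m$, and define $b_m$ and $b_m'$ by
$$e(b_m+Z_m/2)=\kappa((y_+-x)\otimes m),\qquad e(b'_m-Z_m/2)=\kappa((x-y_-)\otimes m).$$
Grouping the terms $pm$ and $-pm$ in \eqref{Leps} gives \eqref{LConv}. A phase whose coefficient $\cK^{-1/2}$ vanishes plays no role and may be redefined.

Under the hypothesis of (a), \eqref{Mom} shows that all nontrivial moments of the $\zeta_{m,y}$ vanish, given $g$. This proves (a).

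In case (b), $y_-=2x_0-y_+$. The stated formulas hold with
$$e(\beta_m)=\kappa((y_+-x_0)\otimes m),\qquad e(m\cdot\theta)=\kappa((x-x_0)\otimes m).$$
Add the matrices $x_0\otimes m$ to the generators of $\mathcal Q$. By \eqref{Tors} and Lemma \ref{LmRel}, $\E\,e(\sum l_m\beta_m+m'\cdot\theta)=0$ for almost every $g$ unless all $l_m$ vanish. This gives the independence and the law of the $\beta_m$. If $x-x_0\notin\Q^d$, then $\theta$ is uniform by \eqref{Tors}. If $x-x_0$ has order $Q$, then $\theta=K^t(x-x_0)$, where $K$ is uniform among the surjective matrices modulo $Q$. So $\theta$ has order $Q$ and its law is $\Gamma$-invariant. Since $\Gamma$ is transitive on the points of order $Q$, (b) follows.

Now let $\cC$ be as in Theorem \ref{ThDF}, with support function $P$. The two matrices $\cR$ are $\nabla^2P(\xi)$ and $-\nabla^2P(-\xi)$. Suppose that they are rationally dependent on a set of positive measure. We argue as in \cite[Section 5]{DF1}. For some $\lambda>0$, the identity $\nabla^2P(\xi)=\lambda\nabla^2P(-\xi)$ holds on a set of positive measure, hence everywhere by analyticity. Changing $\xi$ to $-\xi$ gives $\lambda=1$. Then $P(\xi)-P(-\xi)$ is linear, so $\cC$ has a center of symmetry. Thus case (a) applies to all non-symmetric $\cC$.

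A dilation by $r$ multiplies $\cK^{-1/2}$ by $r^{\frac{d-1}2}$. By Proposition \ref{PrConvex}, the normalized limit law is therefore the same for all pairs $(r,x)$ allowed in Theorem \ref{ThFixed}. Integrating over $(r,x)$ identifies it with $\cD_\cC$. \qed

\section{Non-degeneracy and a counterexample}\label{ScNonDeg}

\subsection{A lower bound}
Let $m_0=(1,0,\dots,0)$ and put
$$A^\xi=\sum_{y\in\Sigma(\xi)}a(\xi,y)\,\kappa((x-y)\otimes m_0).$$

\begin{prop}\label{PrLow}
There is $c=c(d)>0$ such that $\E|\cL|\ge c\int_{\Sp^{d-1}}\E|A^\xi|\,d\xi$.
\end{prop}

\begin{proof}
Formula \eqref{Leps} makes sense for almost every $g\in G$. In this proof $\E_g$ denotes expectation over $\kappa$ with $g$ fixed. The function $\E_g|\cL_\eps|$ is $\Gamma$-invariant, because the law of $\kappa$ is. Write $\xi=X_{m_0}$ and $Z=Z_{m_0}$. Let $Y$ be the part of \eqref{Leps} indexed by the multiples of $m_0$.

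Choose $v\in\R^d$ such that $r_y=v\cdot\cR(\xi,y)v$ is nonzero for all $y$ in the countable set $\Sigma(\xi)$. For $t\in\R$, multiply each $\zeta_{m_0,y}$ by $e(tr_y)$ and leave the other $\zeta_{m,y}$ unchanged. By \eqref{Mom} this preserves all moments, hence the joint law. It changes $Y$ into some $Y^t$ and leaves $\cL_\eps-Y$ unchanged. Therefore $\E_g|Y-Y^t|\le2\E_g|\cL_\eps|$. Since $r_y\ne0$, \eqref{Bessel} shows that the average of $Y^t$ over $0\le t\le S$ tends to zero in mean square as $S\to\infty$. Hence
\begin{equation}\label{YL}
\E_g|Y|\le2\,\E_g|\cL_\eps| .
\end{equation}

Suppose that $2\le|\xi|\le3$, $0\le Z\le1$ and $\eps<1/3$. If $\varphi_\eps(p\xi)\ne0$, then $|p|\le1/\eps$, so $\eta(\eps pZ)=1$. Thus
$$ZY=\sum_{p\ne0}\varphi_\eps(p\xi)\,\frac{A_{pm_0}}{|p\xi|^{\frac{d+1}2}}\,\frac{e(pZ)-1}{2\pi ip}.$$
The $A_{pm_0}$ do not depend on $Z$. Taking the first Fourier coefficient in $Z$ gives $\int_0^1|Y|\,dZ\ge c|A^\xi|$.

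Fix a compact set of positive measure of matrices $X$ of rank $d$ with $2\le|\xi|\le3$, invariant under left multiplication by rotations. Recall that $Z=z(X)m_0+s\cdot\xi$. For each such $X$, take those $s$ for which $0\le Z\le1$ and the component of $s$ orthogonal to $\xi$ has norm at most $1$. This defines a compact subset of $G$, which projects to $G/\Gamma$ with bounded multiplicity. Integrating \eqref{YL} over it and using \eqref{Haar}, we get $\E|\cL_\eps|\ge c\int\E|A^\xi|\,d\xi$. It remains to let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{ThMain}(b)}
We have seen that $\E\cL=0$. If $\sigma(\Sigma)=0$, then all $A_m$ vanish and $\cL=0$. Conversely, suppose that $\cL$ is constant, hence zero. By Proposition \ref{PrLow}, for almost every $\xi$ we have $A^\xi=0$ almost surely.

The variable $A^\xi$ depends only on the first column $\kappa_1(y)=\kappa(y\otimes m_0)$, which lies in the Bohr compactification of $\Z^d$. We claim that the law of $\kappa_1$ is equivalent to Haar measure. Under the Haar measure of $\B$, the conditional probability of $\B^*$ given $\kappa_1$ is a product over primes of positive factors. The factor at $p$ is $1-O(p^{-2})$ unless $\kappa_1$ vanishes modulo $p$. Since $\sum p^{-d}<\infty$, this happens almost surely for only finitely many $p$. The product is therefore almost surely positive, which proves the claim.

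So $A^\xi$ vanishes Haar-almost everywhere, and Parseval's identity gives $\sum_y|a(\xi,y)|^2=0$. By \eqref{Area}, $\sigma(\Sigma)=0$. \qed

\subsection{Proof of Theorem \ref{ThNo}}
Let $\cH$ be the set of continuous functions $h$ on $[0,1]$, with $h(0)=h(1)=\frac12$, whose graph consists of finitely many arcs with constant nonzero $h''$, and such that:
\begin{itemize}
\item[(i)] $h'$ maps Lebesgue measure to the uniform measure on $[-\frac12,\frac12]$;
\item[(ii)] for all but finitely many $s$, the numbers $1/h''(t)$ at the points where $h'(t)=s$ form a linearly independent family over $\Q$.
\end{itemize}
For example, $\frac12+\frac12t(1-t)\in\cH$. Let $\overline\cH$ be the closure of $\cH$ in the uniform norm. For $h\in\overline\cH$, the set $\Omega_h=\{(t,t'):0<t'<h(t)\}$ is a Lipschitz domain in $\T^2$. Let $u_N(h)$ be the mean of $|\Delta_N|$ for this domain. It is a continuous function of $h$.

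Let $h\in\cH$. The upper left entry of $\cR(\xi,y)$ at $y=(t,h(t))$ is $-1/(\xi_2h''(t))$. By (ii) and \eqref{Mom}, for almost every $\xi$ the characters occurring in $A^\xi$ are independent and uniform. By (i), $\sum_{h'(t)=s}1/|h''(t)|=1$ for almost every $|s|<\frac12$. So $\sum_y|a(\xi,y)|^2\ge1/4\pi^2$ on a fixed arc of directions. Khinchin's inequality, Proposition \ref{PrLow} and Theorem \ref{ThMain}(a) now give $\lim u_N(h)\ge c_0$, where $c_0>0$ does not depend on $h$.

Next we show that piecewise linear functions are dense in $\overline\cH$. Cut the graph of $h\in\cH$ into short parabolic arcs, so that the inscribed polygon is close to $h$. Replace each arc by a chain of homothetic copies of itself, with positive ratios summing to $1$. This preserves (i) and multiplies $1/h''$ by the ratios. It also preserves (ii) for almost all choices of the ratios. Indeed, a rational relation valid for all choices has equal coefficients on the copies of each arc, so it comes from a relation for $h$. As the ratios tend to zero, the new graph tends to the inscribed polygon, which therefore lies in $\overline\cH$. For a polygon, $u_N\to0$ by Theorem \ref{ThMain}.

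It follows that for every $j$ the open sets
$$\bigcup_{N\ge j}\{u_N<1/j\}\qquad\text{and}\qquad\bigcup_{N\ge j}\{u_N>c_0/2\}$$
are dense in $\overline\cH$. By Baire's theorem some $h$ belongs to all of them, and then $u_N(h)$ does not converge. By Proposition \ref{PrTail} the variables $\Delta_N$ for $\Omega_h$ are uniformly integrable. Hence they do not converge in distribution. \qed

\end{document}
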